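\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\Lx}{\mathsf{L}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\ts}{\mathsf{t}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tm}{\theta_{\max}}

\begin{document}

\begin{center}
\textbf{\Large Form factors and non-Fermi liquid dynamics of an impurity spin in higher spin XXX chains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{itemize}
\item[] \textbf{Abstract}\quad We consider the XXX chain of spin $k/2$ with one site of spin $j/2\leq k/2$ at a large inhomogeneity, which is the integrable lattice form of the $k$-channel Kondo model. We derive a form factor expansion for the imaginary time autocorrelation function of the impurity spin and control it in the thermodynamic, zero temperature and scaling limits. For an overscreened impurity, $j<k$, we prove the exponent predicted by Affleck and Ludwig. For $k\geq3$, every scaling limit is bounded above and below by multiples of $\tau^{-4/(k+2)}$. After an average over the bare coupling, the spectral density is asymptotic to a positive multiple of $\omega^{4/(k+2)-1}$ for all $k\geq2$, and it is asymptotically linear in $\omega$ when $j=k$. Neither the string hypothesis nor conformal field theory is used.
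\end{itemize}

\tableofcontents

\section{Introduction}

Determinant formulae are known for the form factors of the local spins in XXX chains with arbitrary spins and inhomogeneities. They were obtained by separation of variables in \cite{N} and by algebraic Bethe ansatz in \cite{CM}. Their purpose, as explained in \cite{N}, is to reach the dynamics by expanding correlation functions over the spectrum. For spins larger than $1/2$ this last step is difficult. The thermodynamic limits computed in \cite{K,DM} rest on the string hypothesis, and the long time behavior is read from conformal field theory.

Here we carry out this step for a chain of spins $k/2$ with one impurity of spin $j/2$ and large inhomogeneity $\zeta$. This chain describes the spin sector in the Bethe ansatz solution of the $k$-channel Kondo model \cite{AD,TW}, with $1/\zeta$ proportional to the exchange coupling\footnote{For the same impurities in spin chains see \cite{AJ,S,ZKGA}, and for the formulation as a vertex model see \cite{BK}.}. Nozi\`eres and Blandin \cite{NB} argued that for $j<k$ the impurity is overscreened and does not behave as a Fermi liquid. The Bethe ansatz confirms this for the thermodynamics. The dynamics was obtained by Affleck and Ludwig \cite{AL,LA} from their fusion hypothesis in boundary conformal field theory, which gives at zero temperature
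\begin{equation}
\langle s^z(\tau)s^z(0)\rangle\propto\tau^{-\gamma},\qquad \gamma=\frac{4}{k+2}. \label{pred}
\end{equation}
This agrees with the free fermion solution of an anisotropic two-channel model \cite{EK}. Bootstrap form factors were applied to one-channel models in \cite{LSS}, and the Kondo screening was proved for a hierarchical model in \cite{BGJ}. To our knowledge, (\ref{pred}) has not been proved for any isotropic microscopic model.

Theorem \ref{main} proves (\ref{pred}) for the integrable lattice model. It also determines how the amplitude depends on the impurity spin.

The proof does not evaluate any determinant. The correlation function is an integral of transfer matrix eigenvalues against one positive measure, which is the same for all impurities. The Yang--Baxter relation gives bounds on this measure that are uniform in the size. In the limit, the measure is carried by states with finitely many spinons. On each such state the fusion relations truncate and become quasi-periodic, and the period fixes $\gamma$.

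Several ideas come from earlier work. We use reflection positivity \cite{FILS,EH} and the derivative with respect to a twist as a source of form factors \cite{IK,KKMST}. The spinon picture is that of \cite{FT}, and its restricted structure for higher spin was found in \cite{Re,Fe}. The link between periodicity and exponents is due to \cite{Za,KP}. What is new is the control of the sum over all states, which turns these ideas into a statement on a correlation function.

\section{Higher spin 6-vertex models with an impurity}

We fix $k\geq1$ and put $h=k+2$. Constants $C,c>0$ depend only on $k$ and on their subscripts, and $f\asymp g$ means $cg\leq f\leq Cg$. We write
\[
\St=\{|\im x|<\pi/2\},\qquad f^\pm(x)=f(x\pm i\pi/2),\qquad \K(x)=\frac1{2\pi\cosh x}.
\]
If $f$ is bounded, holomorphic in $\St$ and continuous on $\bar\St$, then $f=\K*(f^++f^-)$ on $\mathbb R$. In particular $\int\K=1/2$. Also $\K*e^{-\beta x}=e^{-\beta x}/(2\cos(\pi\beta/2))$ for $|\beta|<1$.

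\subsection{Higher spin representations}

Let $V_j=\mathbb C^{j+1}$ carry spin $j/2$, and let $\Pi_l$ project $V_j\otimes V_{j'}$ on spin $l$. In the products below, $r$ runs over $|j-j'|/2+1,\dots,(j+j')/2$. The matrices
\[
\mathsf R^{(j,j')}(u)=\sum_l\Pi_l\prod_{r>l}\frac{u+i\pi r}{u-i\pi r}
\]
solve the Yang--Baxter equation \cite{KRS}. The matrix $\mathsf R^{(j,j)}(0)$ is the permutation, and $\mathsf R(u)^{\pm1}=1+O(1/|u|)$ for $|\re u|\geq1$. Taking $j'=k$, we define the Lax operator
\[
\Lx_j(x)=\sum_l\Pi_l\prod_{r\leq l}\bigl(x-i\pi(r-\tfrac12)\bigr)\prod_{r>l}\bigl(x+i\pi(r+\tfrac12)\bigr),
\]
a multiple of $\mathsf R^{(j,k)}(x+i\pi/2)$. For instance $\Lx_1(x)=x-2\pi i\,\mathbf s\cdot\mathbf S$. It is a symmetric matrix and has the crossing property
\begin{equation}
\Lx_j(x)^t=\mathsf C\,\overline{\Lx_j(\bar x)}\,\mathsf C^{-1}. \label{cross}
\end{equation}
Here $t$ is the transposition in either factor, and $\mathsf C$ is the rotation by $\pi$ about the $y$ axis in either factor.

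Consider a ring $V_k^{\otimes N}$, with $N$ even and real inhomogeneities $\xi_a$. The twisted transfer matrices are
\[
\mathsf T_j(x|\alpha)=\tr_0\bigl[e^{\alpha s^z_0}\,\Lx_j(x-\xi_N)_{0N}\cdots\Lx_j(x-\xi_1)_{01}\bigr].
\]
They commute for fixed $\alpha$, and (\ref{cross}) gives $\mathsf T_j(x|\alpha)^\dagger=\mathsf T_j(\bar x|-\bar\alpha)$. We omit $\alpha$ when it vanishes. The $\mathsf T_j(x)$ then have an orthonormal joint eigenbasis.

\subsection{Fusion relations}

We use the fusion relations in their bilinear form \cite{KR,KP,KNS}. For every twist and $1\leq j\leq k$,
\[
\mathsf T_j^+\mathsf T_j^-=\prod_a\prod_r\bigl((x-\xi_a)^2+\pi^2r^2\bigr)+\mathsf T_{j-1}\mathsf T_{j+1}\prod_a(x-\xi_a)^{\delta_{j,k}},\qquad\mathsf T_0=1 .
\]
The first term is a product of quantum determinants. The last factor appears because $k+1$ copies of $\Lx_1$ fuse to $x\Lx_{k+1}(x)$. Put
\[
g_r(x)=2\pi\prod_\pm\frac{\Gamma(\frac r2+\frac34\pm\frac{ix}{2\pi})}{\Gamma(\frac r2+\frac14\pm\frac{ix}{2\pi})},\qquad \kappa_j=\prod_rg_r .
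\]
Then $g_r^+g_r^-=g_{r+1/2}\,g_{r-1/2}=x^2+\pi^2r^2$ and $g_{1/2}=x\coth(x/2)$. The function $\kappa_j$ is holomorphic and has no zeros for $|\im x|<\frac\pi2(|k-j|+3)$.

Let $\M_j(x)$ be the product of the operators $\Lx_j(x-\xi_a)/\kappa_j(x-\xi_a)$, and let $\ts_j(x|\alpha)$ be its twisted trace. The fusion relations become
\begin{equation}
\ts_j^+\ts_j^-=1+\varepsilon_j\,\ts_{j-1}\ts_{j+1},\qquad\varepsilon_j=1\ \ (j<k),\qquad\varepsilon_k=\prod_a\tanh\frac{x-\xi_a}2 . \label{T}
\end{equation}
For real $x$ the operator $\M_j^-(x)$ is unitary. By (\ref{cross}) and the maximum principle, all entries of $\M_j$ therefore have norm at most $1$ on $\bar\St$, and $\|\ts_j\|\leq j+1$ there.

\subsection{The impurity correlation function}

Let $1\leq j\leq k$. The quantum chain is $V_j\otimes V_k^{\otimes\ell}$. Its step in imaginary time is the Hermitian transfer matrix with auxiliary space $V_k$,
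\[
\mathbb T=\tr_0\bigl[\Lx_j(-\zeta)_{\mathrm{imp},0}\,\Lx_k(0)_{\ell,0}\cdots\Lx_k(0)_{1,0}\bigr].
\]
Let $s^z$ be the spin of the impurity. At inverse temperature $N$ and even time $m$, its autocorrelation function is
\[
G_{N,\zeta}(m)=\lim_{\ell\to\infty}\frac{\operatorname{Tr}(\mathbb T^{N-m}s^z\,\mathbb T^ms^z)}{\operatorname{Tr}\mathbb T^N}.
\]
The limit exists by Proposition \ref{ff}. The spectral decomposition of $\mathbb T$ shows that $G_{N,\zeta}$ is nonnegative and nonincreasing for $m\leq N/2$.

The Kondo temperature is of order $e^{-\zeta}$, so we put $m(\tau,\zeta)=2\lfloor\tau e^\zeta/4\rfloor$. A \emph{scaling sequence} consists of even integers $N_i$ and compact intervals $I_i$, possibly reduced to points, with
\[
\min I_i\to\infty,\qquad N_i\,e^{-\max I_i}\to\infty .
\]
The first condition removes the cutoff, and the second sends the temperature to zero. We call the sequence \emph{averaged} if $|I_i|\to\infty$. The scaling function is
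\begin{equation}
\G_j(\tau)=\lim_{i\to\infty}\ \operatorname*{mean}_{\zeta\in I_i}\ G_{N_i,\zeta}\bigl(m(\tau,\zeta)\bigr). \label{scal}
\end{equation}

\begin{theorem}\label{main}
Every scaling sequence has a subsequence along which (\ref{scal}) exists for all $\tau\geq0$ and $1\leq j\leq k$. Each such limit is continuous and decreases from $j(j+2)/12$ to $0$. Let $\gamma=4/(k+2)$.

\textsf{I)} If $j<k$ and $k\geq3$, then
\[
\G_j(\tau)\asymp\tau^{-\gamma}\qquad(\tau\geq1).
\]
If $j=1$ and $k=2$, then $\int_0^\tau\G_1\asymp\log\tau$ for $\tau\geq2$.

\textsf{II)} If the sequence is averaged, then $\G_j(\tau)=\int_0^\infty e^{-\tau\omega}\mathcal A_j(\omega)\,d\omega$ with $\mathcal A_j\geq0$. There are $a,b>0$, independent of $j$, such that for $\omega\to0$
\[
\mathcal A_j(\omega)\sim a\,\sin\frac{\pi j}{k+2}\,\sin\frac{\pi(j+2)}{k+2}\ \omega^{\gamma-1}\quad(j<k),\qquad\mathcal A_k(\omega)\sim b\,\omega .
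\]
Hence $\tau^\gamma\G_j(\tau)$ has a positive limit for all $1\leq j<k$, and $\tau^2\G_k(\tau)\to b$.
\end{theorem}

\section{Characterization of the dominant eigenstate}

We will read the lattice in the crossed channel, where the $N$ time steps form the ring of Section 2.1.

\begin{proposition}\label{dom}
Suppose that $\xi_{N+1-a}=\xi_a$. There is a unit singlet $\Omega$ with $\ts_j(x)\Omega=\Lambda_j(x)\Omega$ and the following properties.

\textsf{I)} For real $x$ and $j\leq k+1$, $\Lambda_j(x)=\|\ts_j(x)\|>0$.

\textsf{II)} For $x\in\bar\St$ and $j\leq k$, $|\Lambda_j(x)|\geq1$ and $\|\ts_j(x)\|\leq|\Lambda_j(x)|$.

\textsf{III)} For real $x$, $\Lambda_k(x)$ is simple and all other eigenvalues of $\ts_k(x)$ have smaller modulus.

\textsf{IV)} $\Omega$ continues analytically to a joint eigenvector $\Omega_\alpha$ of the $\ts_j(x|\alpha)$. For real $x$ and $j\leq k+1$, the logarithm of its eigenvalue is convex in small real $\alpha$.
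\end{proposition}

\begin{proof}
Let $\M'$ be the monodromy matrix of the first half of the ring. Reflect the second half and conjugate its sites by $\mathsf C$. This identifies $V_k^{\otimes N}$ with $\operatorname{End}(V_k^{\otimes N/2})$, on which $SU(2)$ acts by conjugation. For real $x$ and $\alpha$, (\ref{cross}) gives
\begin{equation}
\ts_j(x|\alpha):\ X\mapsto\sum_{a,b}e^{\alpha s^z_{bb}}\,\M'_j(x)_{ab}\,X\,\M'_j(x)_{ab}^\dagger . \label{cp}
\end{equation}
These maps preserve the cone of nonnegative matrices. At $\alpha=0$ they have a common eigenvector $X\geq0$: apply the Perron--Frobenius theorem in a minimal invariant subspace that meets the cone.

The range of any nonnegative eigenvector of all the $\ts_k(x)$ is invariant under the entries of $\M'_k(x)$. These entries generate the full matrix algebra, by the solution of the quantum inverse problem \cite{MT}. That solution applies because the traces of $\M'_k$ at the points $\xi_a-i\pi/2$ are unitary. Hence $X$ is positive definite, and its eigenvalues are the spectral radii of the maps (\ref{cp}). This proves \textsf{I)}.

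The joint eigenspace of the $\ts_k(x)$ that contains $X$ is closed under taking adjoints. A second Hermitian element would produce a singular nonnegative one. So this eigenspace is a line, and $X$ is a singlet. Let $\Omega$ be its normalization.

Let $j\leq k$. On the real axis put $Y_j=\varepsilon_j\Lambda_{j-1}\Lambda_{j+1}$, which is nonnegative. By (\ref{T}), $|\Lambda_j^\pm|^2=1+Y_j\geq1$. The eigenvalue of $\mathsf T_j$ on $\Omega$ is a polynomial of degree $Nj$ with leading coefficient $j+1$. By \textsf{I)} it is continuous in the $\xi_a$, and it never vanishes on $\partial\St$. Its number of zeros in $\St$ is therefore independent of the $\xi_a$.

For $N=2$ and $\xi_1=0$ we have $X=1$, and this polynomial is
\[
\frac1{k+1}\prod_l\bigl(x^2+\pi^2(l+\tfrac12)^2\bigr)\sum_l\frac{2l+1}{x^2+\pi^2(l+\frac12)^2}.
\]
It has no zero in $\St$, because each term of the sum has positive real part there. For larger $N$, send the middle pair of inhomogeneities to infinity. By \textsf{I)} the rescaled polynomial converges, at fixed $x$, to that of the ring with $N-2$ sites. At fixed $x-\xi_{N/2}$ it converges to that of the ring with $2$ sites. These two limits account for all the zeros. By induction there are none in $\bar\St$, and the minimum principle gives $|\Lambda_j|\geq1$.

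Let $t_j$ be any joint eigenvalue and $r_j=t_j/\Lambda_j$. On the real axis (\ref{T}) gives
\begin{equation}
1-|r_j^\pm|^2=q_j\,(1-r_{j-1}r_{j+1}),\qquad q_j=\frac{Y_j}{1+Y_j}\leq q:=1-\frac1{(k+1)^2}. \label{q}
\end{equation}
This is nonnegative by \textsf{I)}, so \textsf{II)} follows from the maximum principle. If $|r_k(x)|=1$ at a real point, then $r_k$ equals its value $1$ at infinity, and the eigenvector is $\Omega$. This proves \textsf{III)}.

By \textsf{III)}, $\Omega_\alpha$ exists. It is a positive definite matrix for small real $\alpha$, so its eigenvalue is the spectral radius $\lim_p(\tr[\ts_j(x|\alpha)^p(1)])^{1/p}$. By (\ref{cp}), each of these traces is a sum of exponentials in $\alpha$ with nonnegative coefficients. This proves \textsf{IV)}.
\end{proof}

\section{Form factors of the local spin operators}

From now on all $\xi_a$ equal $\zeta$. We put
\[
r_j=\ts_j/\Lambda_j,\qquad\delta_j=1-r_j,\qquad c_j=j(j+2)/12,
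\]
and use the same letters for the eigenvalues. On the real axis $0\leq\delta_j\leq2$. Normalize $\langle\Omega,\Omega_\alpha\rangle=1$ and put $\varphi=\partial_\alpha\Omega_\alpha|_{\alpha=0}$. Let $\nu_{N,\zeta}$ be the joint spectral measure of the transfer matrices in the vector $\varphi$. Changing $\zeta$ only translates the variable $x$ in this measure.

\subsection{Expansion of the correlation function}

The operator $U=r_k(\zeta-i\pi/2)$ is the unitary shift of the ring, normalized by $U\Omega=\Omega$. Put
\[
e_j(x)=\partial_\alpha^2\log\Lambda_j(x|\alpha)\big|_{\alpha=0}.
\]

\begin{proposition}\label{ff}
For $j\leq k+1$ and real $x$,
\begin{equation}
\tr_0\bigl(s_0^z\M_j(x)\bigr)\Omega=\Lambda_j(x)\,\delta_j(x)\varphi,\qquad e_j(x)=c_j-2\int\delta_j(x)\,d\nu_{N,\zeta}\ \in[0,c_j]. \label{cocycle}
\end{equation}
For $j\leq k$,
\begin{equation}
G_{N,\zeta}(m)=e_j(0)+2\int\delta_j(0)\,\re U^m\,d\nu_{N,\zeta}. \label{exp}
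\end{equation}
\end{proposition}

\begin{proof}
Write dots for derivatives at $\alpha=0$. Since $\Omega$ is a singlet, $\dot\Lambda_j=0$ and $\langle\Omega,\ddot\ts_j\Omega\rangle=c_j\Lambda_j$. The first derivative of the eigenvalue equation gives the first formula. Since $\dot\ts_j^\dagger=-\dot\ts_j$, the second derivative gives
\[
\ddot\Lambda_j=c_j\Lambda_j+2\langle\Omega,\dot\ts_j\varphi\rangle=c_j\Lambda_j-2\Lambda_j\langle\varphi,\delta_j\varphi\rangle .
\]
The bounds on $e_j$ follow from $\delta_j\geq0$ and Proposition \ref{dom} \textsf{IV)}.

Exchanging rows and columns gives $\operatorname{Tr}\mathbb T^N=\operatorname{Tr}\bigl(\mathsf T_j(0)\mathsf T_k(\zeta)^\ell\bigr)$, and the numerator of $G_{N,\zeta}$ is treated in the same way. By Proposition \ref{dom} \textsf{III)}, the limit $\ell\to\infty$ selects $\Omega$. Factor $\M_j(0)=\M_>\M_\leq$, where $\M_\leq$ contains the first $m$ sites. Then
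\[
G_{N,\zeta}(m)=\langle\Omega,\tr_0(\M_>s_0^z\M_\leq s_0^z)\Omega\rangle/\Lambda_j(0).
\]
Let $Q=S_1^z+\dots+S_m^z$. It commutes with $\M_>$, and $Q+s_0^z$ commutes with $\M_\leq$. Hence
\[
[Q,[Q,\ts_j(0)]]=\tr_0\bigl(\M_>[s_0^z,[s_0^z,\M_\leq]]\bigr).
\]
The expectation of this identity in $\Omega$ reads $\langle Q\Omega,\delta_j(0)Q\Omega\rangle=c_j-G_{N,\zeta}(m)$. The first formula in (\ref{cocycle}), with $j=k$ and continued to $x=\zeta-i\pi/2$, reads $S_1^z\Omega=(1-U)\varphi$. So $Q\Omega=(1-U^m)\varphi$, and (\ref{exp}) follows.
\end{proof}

\subsection{Bounds uniform in the size}

\begin{lemma}\label{bounds}
Let all indices $j,j_i$ be at most $k$. For $x\in\bar\St$ and $p\geq0$,
\begin{equation}
\int|\partial_x^p\delta_j(x)|^2\,d\nu_{N,\zeta}\leq C_p . \label{smooth}
\end{equation}
For $x_1,\dots,x_p\in\bar\St$ with nondecreasing real parts,
\begin{equation}
\int\prod_{i=1}^p|\delta_{j_i}(x_i)|^2\,d\nu_{N,\zeta}\leq C_p\prod_{i=2}^p\bigl(1+\re(x_i-x_{i-1})\bigr)^{-2}. \label{tree}
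\end{equation}
\end{lemma}

\begin{proof}
Put $\mathcal M_j=\M_j/\Lambda_j$. Its entries have norm at most $1$ on $\bar\St$, its trace fixes $\Omega$, and $\tr(s^z\mathcal M_j)\Omega=\delta_j\varphi$.

Fix $j$, and let subscripts now label auxiliary spaces. Differentiating the Yang--Baxter relation at equal arguments gives Sutherland's equation \cite{Su},
\[
(\partial_x\mathcal M_1)\mathcal M_2-\mathcal M_1(\partial_x\mathcal M_2)=[\mathcal M_1\mathcal M_2,\mathsf H_{12}],
\]
with a constant matrix $\mathsf H$. Let $\Psi_p=\mathcal M_1\cdots\mathcal M_p\Omega=\tr_{p+1}\Psi_{p+1}$. In each term of $\partial_x\Psi_p$, this equation moves the derivative to the factor $p+1$, whose trace then annihilates $\Omega$. Thus
\[
\partial_x\Psi_p=\sum_{b=1}^pb\,\tr_{p+1}[\Psi_{p+1},\mathsf H_{b,b+1}].
\]
All derivatives of $\Psi_1$ are therefore bounded, which is (\ref{smooth}).

For $|\re(x-x')|\geq1$, the Yang--Baxter relation gives
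\[
\mathcal M_j(x)\mathcal M_{j'}(x')=\mathsf R^{-1}\mathcal M_{j'}(x')\mathcal M_j(x)\mathsf R,\qquad\mathsf R^{\pm1}=1+O(1/|x-x'|).
\]
So the commutator of $r_{j'}(x')$ with an entry of $\mathcal M_j(x)$ is a combination of products of two entries, with coefficients $O(1/(1+|\re(x-x')|))$. This is also trivially true when $|\re(x-x')|<1$. For any operator $B$ we have $\delta_{j'}(x')B\Omega=[B,r_{j'}(x')]\Omega$. Start from $B=\tr(s^z\mathcal M_{j_1}(x_1))$ and apply this for $x_2,\dots,x_p$ in turn. The Leibniz rule gives (\ref{tree}).
\end{proof}

\section{Thermodynamic limit of the form factors}

Fix a scaling sequence and let $\nu_i$ be the mean of $\nu_{N_i,\zeta}$ over $\zeta\in I_i$. Along the sequence, $\varepsilon_k\to0$ locally uniformly in $\St$, and $|\varepsilon_k|\leq1$ there. All limits below are uniform in $\zeta\in I_i$. Put
\[
d_j=\frac{\sin(\pi(j+1)/h)}{\sin(\pi/h)},\qquad\text{so that}\quad d_0=d_k=1,\quad d_j^2=1+d_{j-1}d_{j+1}.
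\]

\subsection{Sum rules}

\begin{lemma}\label{sum}
For $j\leq k$ and real $x$, we have $\Lambda_j(x)\to d_j$ and $e_j(x)\to0$.
\end{lemma}

\begin{proof}
By Proposition \ref{dom} and by (\ref{T}), differentiated twice in $\alpha$,
\[
\log\Lambda_j=\K*\log(1+Y_j),\qquad e_j=\K*\bigl[q_j(e_{j-1}+e_{j+1})\bigr].
\]
All these functions are uniformly bounded, and $Y_k\to0$ pointwise. So $\Lambda_k\to1$ and $e_k\to0$. Let $\Delta$ be the supremum over $j$ and $x$ of $\limsup|\log(\Lambda_j(x)/d_j)|$. Fatou's lemma gives $\Delta\leq q\Delta$, so $\Delta=0$. The same argument applies to $\limsup e_j(x)$.
\end{proof}

Let $\mathcal X$ be the set of tuples $r=(r_1,\dots,r_k)$ of holomorphic functions on $\St$ that are real on $\mathbb R$ and bounded by $1$. It is compact and metrizable for locally uniform convergence. Let $\mathbf 1$ be the constant tuple and $D=\sum_{j\leq k}\delta_j(0)$. Since $\re\delta_j\geq0$, Harnack's inequality gives $|\delta_j(x)|\leq C_xD$ for $x\in\St$. In particular $D$ vanishes only at $\mathbf1$.

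By (\ref{cocycle}), $\int D\,d\nu_i\leq C$. Along a subsequence, $\nu_i$ therefore converges vaguely to a measure $\nu$ on $\mathcal X\setminus\{\mathbf1\}$. By lower semicontinuity, $\nu$ satisfies (\ref{smooth}) and (\ref{tree}) at points of $\St$. The next result shows that no weight is lost at $\mathbf1$.

\begin{proposition}\label{tight}
We have $\lim_{\epsilon\to0}\limsup_i\int_{D<\epsilon}D\,d\nu_i=0$. Hence $\delta_j(x)\nu_i\to\delta_j(x)\nu$ weakly on $\mathcal X$, and
\begin{equation}
2\int\delta_j(x)\,d\nu=c_j\qquad(x\in\mathbb R,\ j\leq k). \label{sumrule}
\end{equation}
\end{proposition}

\begin{proof}
For real $x$ put $b_j(x)=\lim_\epsilon\limsup_i\int_{D<\epsilon}\delta_j(x)\,d\nu_i$, which lies in $[0,c_j/2]$. On the real axis $2\re\delta_j^+=1-|r_j^+|^2+|\delta_j^+|^2$. By (\ref{q}), every eigenvalue therefore satisfies
\[
\delta_j\leq\K*\bigl[q_j(\delta_{j-1}+\delta_{j+1})+|\delta_j^+|^2\bigr].
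\]
For real $y$ and small $\eta>0$, compare $\delta_j^+(y)$ with $\delta_j^+(y-i\eta)$. By (\ref{smooth}) and Harnack's inequality,
\[
\int_{D<\epsilon}|\delta_j^+(y)|^2\,d\nu_i\leq C\eta^2+C_{y,\eta}\,\epsilon .
\]
The left side is also bounded uniformly in $y$. So the quadratic term does not contribute to $b_j$. Since $q_k\to0$ and $\int\delta_{k+1}\,d\nu_i\leq c_{k+1}/2$, Fatou's lemma gives $b_k=0$. It also gives $b_j\leq q\,\K*(b_{j-1}+b_{j+1})$ for $j<k$, with $b_0=0$. Hence all $b_j$ vanish. The sum rule follows from (\ref{cocycle}) and Lemma \ref{sum}.
\end{proof}

\subsection{Decomposition into spinons}

Let $\Sigma_j=\{|\im x|<\frac\pi2(h-j)\}$. We call $r\in\mathcal X$ a \emph{spinon state} if the functions $t_j=d_jr_j$ have the following properties.
\begin{itemize}
\item They are meromorphic on $\mathbb C$, and $t_j$ is holomorphic in $\Sigma_j$.
\item They tend to $d_j$ as $\re x\to\pm\infty$, uniformly for bounded $\im x$.
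\item With $t_0=1$ and $t_{k+1}=0$, they satisfy for $1\leq j\leq k$
\begin{equation}
t_j^+t_j^-=1+t_{j-1}t_{j+1},\qquad t_k(x)=\prod_{l=1}^n\tanh\frac{x-\theta_l}2, \label{limT}
\end{equation}
where $n$ is even and the rapidities $\theta_l$ are real.
\end{itemize}
We write $\tm=\max_l\theta_l$ and $P=\sum_le^{\theta_l}$. For $u\in\mathbb Z$, let $n_u$ be the number of rapidities in $[u,u+1)$.

We will use twice the following consequence of Liouville's theorem:
\begin{quote}
$(*)$ If $v$ is holomorphic and has no zeros near $\bar\St$, has nonzero limits at both ends, and satisfies $v^+v^-=1$, then $v$ is constant.
\end{quote}
Indeed, such a $v$ extends to a bounded entire function of period $2\pi i$.

\begin{proposition}\label{spinons}
The measure $\nu$ is carried by spinon states. For all $u$ and $p$,
\begin{equation}
\int_{n_u>0}n^p\,d\nu\leq C_p . \label{mom}
\end{equation}
\end{proposition}

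\begin{proof}
By (\ref{tree}) with $p=2$, the integral $\int_{\mathbb R}\delta_j(x)^2dx$ is finite for $\nu$-almost every $r$. By normality, $r_j\to1$ at both ends of $\St$, locally uniformly in $\im x$. In particular no $r_j$ vanishes identically. Each point of the support of $\nu$ is a limit of eigenvalues along the sequence. By Lemma \ref{sum}, the corresponding eigenvalues of $\ts_j$ converge to $t_j$ in $\St$. They are holomorphic in $\Sigma_j$, and we claim that they converge there.

These eigenvalues are uniformly bounded on $\bar\St$ and do not tend to zero. Jensen's inequality in the strips $|\im x|<y$, for $y\leq\pi/2$, shows that their log-moduli are bounded in $L^1$ on bounded subsets of $\bar\St$. Now solve (\ref{T}) for $t_j^+$ or for $t_j^-$. It follows that $\log^+$ of their moduli is bounded in $L^1$ on bounded subsets of $\{|\im x|<\pi\}$. By subharmonicity they are locally bounded in this strip, so they converge there.

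Suppose that convergence holds for each $j$ in $|\im x|<\frac\pi2\min(p,h-j)$, with $p\geq2$. For $j<h-p$, relation (\ref{T}) gives convergence in $|\im x|<\frac\pi2(p+1)$ away from a discrete set. The maximum principle removes this set. The claim follows by induction.

Passing to the limit in (\ref{T}) gives the first relation in (\ref{limT}), which continues the $t_j$ meromorphically to $\mathbb C$. The argument just given also applies to the real translates of $(t_j)$. It shows that $t_j\to d_j$ at both ends of $\Sigma_j$, and (\ref{limT}) extends this to any horizontal strip.

Since $t_k^+t_k^-=1$ and $t_k$ is holomorphic for $|\im x|<\pi$, the zeros of $t_k$ in $\bar\St$ are real. They are finitely many because $t_k\to1$. Dividing by the product of hyperbolic tangents and applying $(*)$ gives the formula for $t_k$, with $n$ even.

It remains to prove (\ref{mom}). If $n_u>0$, then $\delta_k(u)\geq1/2$. So for $u_0\leq\dots\leq u_p$, (\ref{tree}) gives
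\begin{equation}
\nu(n_{u_0}>0,\dots,n_{u_p}>0)\leq C_p\prod_{i=1}^p(1+u_i-u_{i-1})^{-2}. \label{cells}
\end{equation}
On the real axis $t_k^-=e^{i\psi}$, with $\psi'(x)=\sum_l1/\cosh(x-\theta_l)$. Hence $n_u\leq C\psi'(u)$ and $|\psi^{(p)}|\leq C_p\psi'$ for $p\geq1$. It follows that $|\partial^pt_k^-|\geq(\psi')^p/2$ when $\psi'\geq C_p$. By Fatou's lemma, (\ref{smooth}) for $\nu$ extends to $\partial\St$, so $\int n_u^p\,d\nu\leq C_p$ for $p\geq1$.

Now expand $n^p=\sum n_{u_1}\cdots n_{u_p}$. By H\"older's inequality, the contribution of each term to (\ref{mom}) is at most $C_p$ times the power $3/4$ of the corresponding bound (\ref{cells}). These bounds are summable.
\end{proof}

\section{Transfer matrix eigenvalues on the spinon states}

In this section $k\geq2$. From now on $q_j$ denotes its limiting value $v_j/d_j^2$, where
\[
v_j=d_{j-1}d_{j+1}=d_j^2-1,\qquad v_0=v_k=0.
\]
With this value, (\ref{q}) holds on spinon states for $j<k$. From $d_{j-1}+d_{j+1}=2\cos(\pi/h)\,d_j$ we get
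\begin{equation}
q_j(v_{j-1}+v_{j+1})=2\cos(2\pi/h)\,v_j\qquad(1\leq j<k). \label{perron}
\end{equation}
So $v$ is the Perron--Frobenius eigenvector of the matrix $\mathsf A$ defined by the left side.

\subsection{Polynomial form of the eigenvalues}

Put
\[
\phi(x)=2\cosh\frac{2x}h+2\cos\frac{2\pi}h,\qquad\chi=\exp(\K*\log\phi),\qquad\chi_0(x)=e^{-x/h}\chi(x),
\]
and continue $\chi$ by the relation $\chi^+\chi^-=\phi$. The zeros of $\phi$ closest to the real axis are $\pm i\pi k/2$. So, for $|\im x|\leq\frac\pi2(k+3)$, the function $\chi$ has simple zeros at $\pm\frac{i\pi}2(k+1)$, simple poles at $\pm\frac{i\pi}2(k+3)$, and no others. Also $\chi(x)\sim e^{\pm x/h}$ as $\re x\to\pm\infty$.

\begin{lemma}\label{poly}
For each spinon state there is a polynomial $\mathsf p$ of degree at most $n$ such that
\[
t_1(x)\prod_l\chi_0(x-\theta_l)=\mathsf p(e^{-2x/h}).
\]
If $n=0$, then $r=\mathbf1$.
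\end{lemma}

\begin{proof}
Put $B_j=(t_{j+1}^++t_{j-1}^-)/t_j$ and $B_0=t_1^+$. Relation (\ref{limT}) gives $B_j=B_{j-1}^+$. Hence
\begin{equation}
t_{j+1}^+(x)+t_{j-1}^-(x)=t_j(x)\,t_1\bigl(x+\tfrac{i\pi}2(j+1)\bigr)\qquad(1\leq j\leq k). \label{lin}
\end{equation}
Taking $j=k$ and using the reality of the $t_j$, we obtain
\[
t_1(x\pm i\pi h/2)=t_{k-1}(x)/t_k^\pm(x).
\]

The two functions
\[
\chi_\pm(x)=\frac{\chi(x\pm i\pi h/2)}{\tanh\frac12(x\pm i\pi/2)}
\]
are holomorphic and have no zeros near $\bar\St$. The product of the two shifts of $\chi_\pm$ by $\pm i\pi/2$ equals $\phi(x+i\pi h/2)$ for both signs. The ratio $\chi_+/\chi_-$ tends to $-1$ at both ends, so it equals $-1$ by $(*)$.

Let $F(x)=t_1(x)\prod_l\chi(x-\theta_l)$. It is holomorphic in $\Sigma_1$, and
\[
F(x\pm i\pi h/2)=t_{k-1}(x)\prod_l\chi_\pm(x-\theta_l).
\]
The right side is holomorphic near $\bar\St$. It is independent of the sign because $n$ is even. So $F$ is entire with period $i\pi h$, and it grows like $e^{n|\re x|/h}$. This proves the first claim. If $n=0$, then $t_1$ is constant, and so are all the $t_j$ by (\ref{lin}).
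\end{proof}

\subsection{Asymptotics beyond the last spinon}

\begin{proposition}\label{asym}
Consider a spinon state with $n\geq2$, translated so that $\tm=0$. Let $1\leq j<k$.

\textsf{I)} Suppose that $k\geq3$. Then
\[
|\delta_j(x)|\leq Cn^6e^{-\gamma\re x}\quad(x\in\bar\St),\qquad\delta_j(x)\geq ce^{-\gamma x}\quad(x\geq0).
\]
Moreover $e^{\gamma x}\delta_j(x)\to Av_j$ as $\re x\to+\infty$ in $\bar\St$, where $A>0$ depends only on the state.

\textsf{II)} Suppose that $k=2$. Then, for $x\geq0$,
\[
c(1+x)e^{-x}\leq\delta_1(x)\leq Cn^6(1+x)e^{-x},\qquad|\delta_1^+(x)|^2\leq Cn^6e^{-x}.
\]
Moreover $e^x|\delta_1^+(x)|^2\to0$ as $x\to+\infty$.
\end{proposition}

\begin{proof}
Put $w=e^{-2x/h}$. Then $\log\chi_0=\K*\log\bigl(1+2\cos(2\pi/h)w+w^2\bigr)$. Subtract from the last logarithm its Taylor terms $w^p$ with $2p<h$, and convolve. We get
\begin{equation}
\log\chi_0(x)=\sum_{1\leq p<h/2}a_pw^p+O\bigl(\re x\;e^{-\re x}\bigr)\qquad(\re x\geq1), \label{chi}
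\end{equation}
with constants $a_p$. This holds uniformly for bounded $\im x$, by shifting the contour and using $\chi^+\chi^-=\phi$.

On the real axis $|t_1|\leq d_1$, and all $\theta_l\leq0$. So Lemma \ref{poly} gives $|\mathsf p(w)|\leq C$ for $0\leq w\leq1/n$. We now use Bernstein's estimate: a polynomial of degree $n$ that is bounded by $1$ on $[-1,1]$ is bounded at $z\in\mathbb C$ by $\max_\pm|z\pm\sqrt{z^2-1}|^n$. It shows that $|\mathsf p(w)|\leq C$ on the complex disc $|w|\leq n^{-3}$.

Define $X$ by $e^{2X/h}=n^3$, so that $e^{\gamma X}=n^6$. Cauchy's estimates for $\mathsf p$ and (\ref{chi}) give an expansion of $t_1(X+y)$ with constants independent of the state. By (\ref{lin}), every $t_j$ is a polynomial in shifts of $t_1$. Hence, for $\re y\geq1$ and bounded $\im y$,
\begin{equation}
\delta_j(X+y)=\sum_{1\leq p<h/2}a_{j,p}\,e^{-2py/h}+O\bigl(\re y\;e^{-\re y}\bigr),\qquad|a_{j,p}|\leq C. \label{series}
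\end{equation}
The formula for $t_k$ shows that $a_{k,p}=0$.

Insert (\ref{series}) in (\ref{limT}). At order $p=1$ we get $\mathsf Aa_{\cdot,1}=2\cos(\pi/h)\,a_{\cdot,1}$. This number exceeds the spectral radius $2\cos(2\pi/h)$ of $\mathsf A$, so $a_{\cdot,1}=0$. If $k\geq3$, the order $p=2$ is present. It gives $\mathsf Aa_{\cdot,2}=2\cos(2\pi/h)\,a_{\cdot,2}$, so $a_{\cdot,2}$ is a multiple of $v$. Together with the trivial bound $|\delta_j|\leq2$ for $\re y\leq1$, this proves all the upper bounds and limits. The positivity of $A$ will follow from the lower bound.

For the lower bounds put $f_j=1-|r_j|\leq\delta_j$ on the real axis, and $\Phi(s,t)=s+t-st$. We have $|r_j|\leq2\K*|r_j^+|$ and $2-2|r_j^+|\geq1-|r_j^+|^2$. So (\ref{q}) gives
\begin{equation}
f_j\geq q_j\,\K*\Phi(f_{j-1},f_{j+1})\qquad(1\leq j<k). \label{super}
\end{equation}
Moreover $f_0=0$ and $f_k(x)\geq1-\tanh(|x|/2)\geq e^{-|x|}$. For $k=2$ this already gives the lower bound. For $k\geq3$, iterating (\ref{super}) gives $f_j\geq c_{x_1}$ on any interval $[0,x_1]$.

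Choose $\gamma<\beta<\min(1,2\gamma)$. Let $g(x)=e^{-\gamma x}+e^{-\beta x}$ for $x\geq0$ and $g(x)=0$ for $x<0$. For $x\geq0$,
\[
2\cos(\pi\gamma/2)\,\K*g=e^{-\gamma x}+\lambda e^{-\beta x}+O(e^{-x}),\qquad\K*g^2\leq Ce^{-\beta x},
\]
where $\lambda=\cos(\pi\gamma/2)/\cos(\pi\beta/2)>1$. Put $\underline f_j=\epsilon v_jg$. Take first $x_1$ large and then $\epsilon$ small, both depending only on $k$. By (\ref{perron}),
\[
\underline f_j\leq q_j\,\K*\Phi(\underline f_{j-1},\underline f_{j+1})\quad(x\geq x_1),\qquad\underline f_j\leq f_j\quad(x\leq x_1).
\]
On $[0,1]^2$ the function $\Phi$ is nondecreasing and $1$-Lipschitz in each variable. So $\Delta=\sup_{j,x}(\underline f_j-f_j)_+$ satisfies $\Delta\leq q\Delta$. Hence $f_j\geq\underline f_j$, which is the lower bound.
\end{proof}

\section{Scaling limit of the correlation function}

By Proposition \ref{spinons} and Lemma \ref{poly}, $\nu$ is carried by spinon states with $n\geq2$. For $k=1$ this is immediate from (\ref{limT}). We fix $j\leq k$ and put $\sigma_i=2\delta_j(0)\nu_i$ and $\sigma=2\delta_j(0)\nu$.

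\subsection{Convergence of the expansion}

\begin{proposition}\label{conv}
Along the chosen subsequence, the limit (\ref{scal}) exists and
\begin{equation}
\G_j(\tau)=\int\cos(\tau P)\,d\sigma . \label{cos}
\end{equation}
\end{proposition}

\begin{proof}
Let $E_R\subset\mathcal X$ be the closed set on which $|\delta_k(x)|\leq1/2$ for all $x\in\St$ with $\re x\geq R$. We first show that
\begin{equation}
\lim_{R\to\infty}\limsup_i\sigma_i(\mathcal X\setminus E_R)=0. \label{ER}
\end{equation}
By Proposition \ref{tight} we may restrict to the set $D\geq\epsilon$. On an interval $[u,u+1]$ we have
\[
\sup|f|^2\leq C\bigl(\|f\|_2^2+\|f\|_2^{3/2}\|f''\|_2^{1/2}\bigr).
\]
Apply this to $f=\delta_k^-$, with $u\geq1$. Use (\ref{tree}) with first point $0$, then (\ref{smooth}) and H\"older's inequality. We get
\[
\int_{D\geq\epsilon}\ \sup_{[u,u+1]}|\delta_k^\pm|^2\,d\nu_i\leq C_\epsilon u^{-3/2}.
\]
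Sum over $u\geq R/2-1$. Within $D\geq\epsilon$, we find $|\delta_k^\pm|\leq1/4$ on $[R/2,\infty)$ outside a set of measure $C_\epsilon R^{-1/2}$. For large $R$, the Poisson formula shows that this condition implies membership in $E_R$. This proves (\ref{ER}).

Take an eigenvalue in $E_R$. The principal logarithm of $r_k$ is bounded on the half-strip $\re x\geq R$. Cauchy's formula with the kernel $1/\sinh(z-x)$ gives, inside this half-strip,
\[
\log r_k(x)=\int_R^\infty\K(x-y)\log|r_k^+(y)|^2\,dy+\frac1{2\pi i}\int_{R+i\pi/2}^{R-i\pi/2}\frac{\log r_k(z)}{\sinh(z-x)}\,dz .
\]
Let $x\to\zeta-i\pi/2$. By the finite size relation (\ref{q}), $\bigl|\log|r_k^+(y)|^2\bigr|\leq C\tanh^N\frac{y-\zeta}2$. Since
\[
\int_0^\infty\frac{\tanh^N(y/2)}{\sinh y}\,dy=\frac1N,
\]
the first term is $O(1/N)$. Expanding the second term, we obtain
\[
\log U=-2ie^{-\zeta}P_R+O_R(e^{-3\zeta})+O(1/N),\qquad P_R=\frac1{2\pi i}\int_{R+i\pi/2}^{R-i\pi/2}e^z\log r_k(z)\,dz .
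\]
The function $P_R$ is real and continuous on $E_R$. On a spinon state in $E_R$ we have
\[
\log r_k(z)=-2\sum_{p\ \mathrm{odd}}\frac1p\sum_le^{p(\theta_l-z)},
\]
so $P_R=P$.

For $m=m(\tau,\zeta)$ we have $2me^{-\zeta}\to\tau$ and $m/N\to0$. Hence $U^m=e^{-i\tau P_R}+o(1)$, uniformly on $E_R$. Extend $\cos(\tau P_R)$ to a continuous function on $\mathcal X$ bounded by $1$. Now use (\ref{exp}), Lemma \ref{sum} and the weak convergence $\sigma_i\to\sigma$, and let $R\to\infty$ by means of (\ref{ER}). This gives (\ref{cos}).
\end{proof}

By (\ref{cos}) and (\ref{sumrule}), $\G_j$ is continuous and $\G_j(0)=c_j$. It is nonnegative and nonincreasing, as a limit of such functions. Finally,
\begin{equation}
\frac2T\int_0^T\Bigl(1-\frac\tau T\Bigr)\G_j(\tau)\,d\tau=\int\Bigl(\frac{\sin(TP/2)}{TP/2}\Bigr)^2d\sigma . \label{fejer}
\end{equation}
The right side tends to $0$ as $T\to\infty$, because $P>0$. So $\G_j(\tau)\to0$. The first assertions of Theorem \ref{main} are proved.

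\subsection{Two-sided bounds}

\begin{proof}[Proof of Theorem \ref{main} \textsf{I)}]
We first show that there are $R$ and $\bar n$, depending only on $k$, such that
\begin{equation}
\nu\bigl(|\tm-\vartheta|\leq R,\ n\leq\bar n\bigr)\geq c\qquad\text{for all }\vartheta\in\mathbb R. \label{mass}
\end{equation}
All our estimates on $\nu$ are invariant under translations, so we take $\vartheta=0$. In the sum rule $\int\delta_k(0)\,d\nu=c_k/2$ we bound three contributions.
\begin{itemize}
\item If $\tm<-R$, then $\delta_k(0)\leq2ne^{\tm}$. By (\ref{mom}), these states contribute at most $Ce^{-R}$.
\item If $\delta_k(0)<\eta<1/2$, then $\delta_k(0)\leq\min(\eta,2\sum_le^{-|\theta_l|})$. By (\ref{mom}), these states contribute at most $C\sum_u\min(\eta,e^{-|u|})\leq C\eta\log(1/\eta)$.
\item By (\ref{tree}), the states with $\delta_k(0)\geq\eta$ and $\tm>R$ contribute at most $C/(\eta^2R)$.
\end{itemize}
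Choosing $\eta$ small and then $R$ large gives $\nu(|\tm|\leq R)\geq c_k/8$. By (\ref{mom}), at least half of this mass has $n\leq\bar n$ for a suitable $\bar n$. This proves (\ref{mass}).

Let $k\geq3$, $j<k$ and $\epsilon\leq1$. If $P\leq\epsilon$, then $\tm\leq\log\epsilon$. Proposition \ref{asym} and (\ref{mom}) give
\[
\sigma(P\leq\epsilon)\leq C\sum_{u\leq\log\epsilon}e^{\gamma u}\int_{n_u>0}n^6\,d\nu\leq C\epsilon^\gamma .
\]
Conversely, apply (\ref{mass}) with $\vartheta=\log(\epsilon/\bar n)-R$. These states have $P\leq\epsilon$, and $\delta_j(0)\geq c\epsilon^\gamma$ by Proposition \ref{asym}. So $\sigma(P\leq\epsilon)\asymp\epsilon^\gamma$, and (\ref{fejer}) is $\asymp T^{-\gamma}$ for $T\geq1$.

Since $\G_j$ is nonincreasing, it follows that $\G_j(T)\leq CT^{-\gamma}$. Now split the left side of (\ref{fejer}) at $\eta T$. Because $\gamma<1$, we get
\[
cT^{-\gamma}\leq C\eta^{1-\gamma}T^{-\gamma}+2\G_j(\eta T).
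\]
A small fixed $\eta$ gives the lower bound.

For $k=2$, the same argument gives $\sigma(P\leq\epsilon)\asymp\epsilon\log(1/\epsilon)$ for $\epsilon\leq1/2$. So (\ref{fejer}) is $\asymp T^{-1}\log T$ for $T\geq2$, which proves the claim.
\end{proof}

\subsection{The spectral density}

\begin{proof}[Proof of Theorem \ref{main} \textsf{II)}]
Since $\nu_{N,\zeta+t}$ is a translate of $\nu_{N,\zeta}$ and $|I_i|\to\infty$, the measure $\nu$ is invariant under translations. Every spinon state with $n\geq2$ is the translate by $\vartheta=\log P$ of a unique state with $P=1$. Hence $\nu=\mu\otimes d\vartheta$, where $\mu$ is a measure on the states with $P=1$. It is nonzero by (\ref{sumrule}). By (\ref{mom}),
\[
\int n^p\,d\mu=\int_{0\leq\tm<1}n^p\,d\nu<\infty\qquad\text{for all }p\geq0.
\]
Formula (\ref{cos}) becomes
\[
\G_j(\tau)=2\int d\mu\ \re\int_{\mathbb R}\delta_j(x)\exp(-i\tau e^{-x})\,dx .
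\]
The exponential is bounded by $1$ for $0\leq\im x\leq\pi/2$, and $\delta_j$ tends to $0$ at both ends of this strip. So we may move the contour to $\im x=\pi/2$, where the exponential equals $\exp(-\tau e^{-\re x})$. Since $\re\delta_j^+\geq0$, Tonelli's theorem gives the Laplace representation, with
\begin{equation}
\mathcal A_j(\omega)=\frac2\omega\int\re\delta_j^+(-\log\omega)\,d\mu . \label{A}
\end{equation}

Let $x=-\log\omega\to+\infty$. The states with $P=1$ have $\tm\leq0$, so Proposition \ref{asym} and the moments of $\mu$ justify dominated convergence in each of the following cases.

If $k\geq3$ and $j<k$, then $2e^{\gamma x}\re\delta_j^+(x)\to2\cos(2\pi/h)\,Av_j$. Here $A>0$ refers to the state with $P=1$. Therefore
\[
\mathcal A_j(\omega)\sim2\cos(2\pi/h)\,v_j\,\omega^{\gamma-1}\int A\,d\mu,\qquad v_j=\frac{\sin(\pi j/h)\sin(\pi(j+2)/h)}{\sin^2(\pi/h)}.
\]

If $k=2$ and $j=1$, then (\ref{q}) gives $2\re\delta_1^+=\delta_2/2+|\delta_1^+|^2$. Moreover $\delta_2(x)\leq2e^{-x}$ for $x\geq0$, and $\delta_2(x)\sim2e^{-x}$. So $\mathcal A_1(\omega)\to\int d\mu$.

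If $j=k$, then $2\re\delta_k^+=|\delta_k^+|^2=4\sin^2\bigl(\sum_l\arctan e^{\theta_l-x}\bigr)$. This is at most $4e^{-2x}$ and is asymptotic to it. So $\mathcal A_k(\omega)\sim4\omega\int d\mu$.

The asymptotics in $\tau$ follow by Laplace transformation.
\end{proof}

\section{Conclusion and outlook}

We have obtained a convergent spinon expansion (\ref{A}) for the dynamical structure factor of the impurity spin, and we have derived the overscreened exponent $4/(k+2)$ from it. For two channels the structure factor tends to a nonzero constant at zero frequency. For an exactly screened impurity it vanishes linearly, as in a Fermi liquid. Lemma \ref{sum} also gives the residual entropy $\log d_j$ of the impurity without the string hypothesis.

The theorem concerns the integrable regularization, with imaginary time generated by the transfer matrix. We have not compared it with other cutoffs of the Kondo Hamiltonian. We have also not proved that the scaling function is independent of the sequence. For this reason the sharp asymptotics is stated for averaged sequences. If $G_{N,\zeta}(m(\tau,\zeta))$ has a limit along all scaling sequences, then part \textsf{II)} applies to that limit.

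The same measure $\nu$ should govern the correlations of the chain without impurity. Their staggered part comes from states with an odd number of spinons on each side of a long gap in rapidity. The exponent $3/(k+2)$ predicted in \cite{AH} should describe the weight of these states, which the present estimates do not determine.

\end{document}
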